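# The conjugator length functions of finitely presented groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to the standard equivalence, all conjugator length functions of finitely presented groups. They are the functions that measure least witnesses in recursively enumerable relations. For groups with solvable conjugacy problem they are exactly the computable functions. In particular, there is no gap between $n$ and $n^2$, and there is a finitely presented group with linear conjugator length and unsolvable word problem.

## 1. Introduction

For a finitely generated group $G$, let $\mathrm{CL}_G(n)$ be the least $N$ such that any two conjugate words of total length at most $n$ are conjugate by a word of length at most $N$. Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and write $f\sim g$ if $f\preceq g\preceq f$. Which functions are equivalent to $\mathrm{CL}_G$ for a finitely presented group $G$? See [BRS] for a survey of this problem.

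**Previous results.** Bridson and Riley [BR] realized $n^\alpha$ for a dense set of $\alpha\ge2$, as well as some very fast-growing functions. Gillis and Wagner [GW1] realized every Dehn function, and every time function of an $S$-machine that is at least quadratic. In [GW2] they constructed a finitely presented group with quadratic conjugator length and unsolvable word problem.

Using infinite presentations, Vandeputte [V] and Goffer–Mihaila–Osin [GMO] showed that every non-decreasing function of at least linear growth occurs for a finitely *generated* group. For finitely presented groups no characterization was known (see [DV]), and no example strictly between $n$ and $n^2$ was known.

**New results.** Let $W\subseteq\{1,2\}^*\times\mathbb N$ be recursively enumerable. Put
$$\mu(a)=\min\{m:(a,m)\in W\},\qquad f_W(n)=\max\{\mu(a):\operatorname{len}(a)\le n,\ \mu(a)<\infty\},$$
where $\min\emptyset=\infty$ and $\max\emptyset=0$. Call $f_W$ a *witness function*. Every computable non-decreasing $f$ is one: take $\mu(a)=f(\operatorname{len}a)$.

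**Theorem 1.** *Let $f:\mathbb N\to\mathbb N$ be non-decreasing.*

*(a) $f\sim\mathrm{CL}_G$ for some finitely presented $G$ if and only if $f$ is equivalent to a witness function.*

*(b) $f\sim\mathrm{CL}_G$ for some finitely presented $G$ with solvable conjugacy problem if and only if $f$ is equivalent to a computable non-decreasing function.*

*(c) Every function in (a), including $f(n)=n$, occurs for a finitely presented group with unsolvable word problem.*

The "only if" directions are easy. Let $G$ be finitely generated and recursively presented. Encode pairs of words by strings of comparable length, and put $(a,m)\in W$ if the pair encoded by $a$ has a conjugator of length at most $m$. Then $W$ is recursively enumerable and $f_W\sim\mathrm{CL}_G$. If the conjugacy problem is solvable, then $\mathrm{CL}_G$ is computable.

**Corollary 2.**

1. *The conjugator length function of every finitely generated recursively presented group is equivalent to that of a finitely presented group.*
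2. *The functions $n\log n$, $n\log\log n$ and $n^\alpha$, for every computable real $\alpha\ge1$, occur for finitely presented groups with solvable conjugacy problem.*
3. *For some $\alpha\in(2,3)$, the function $n^\alpha$ occurs but is not equivalent to a Dehn function or to the time function of an $S$-machine.*

*Proof.* Only (3) needs comment, and we argue as in [SBR]. A polynomially bounded Dehn function or time function is primitive recursive, by exhaustive search. If it is equivalent to $n^\alpha$, then $\alpha$ can be approximated primitive recursively to any given precision. Some computable $\alpha\in(2,3)$ cannot be so approximated. ∎

Part (2) answers [GW1, Problem 1′] and the question of density of exponents in $[1,2]$ from [BRS, Open Problem 5.1]. Part (3) answers [GW2, Question 3] negatively. Concerning [GW2, Question 1], Theorem 1(c) shows that even linear conjugator length imposes no computable bound on the Dehn function.

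**Method.** We represent a machine by affine maps between lattices, in the tradition of Conway and of Aanderaa–Cohen. We then build a tower of 17 centralizing extensions. In this tower a computation from $c$ to $c'$ equals $\sigma(c)\sigma(c')^{-1}$, so its length depends only on its endpoints. The relations resemble those in the Dicks–Leary presentations of Bestvina–Brady groups.

The tower has linear conjugator length, whatever the machine. An eighteenth extension forces certain conjugators to pay for one intermediate configuration, and this produces $f_W$.

We use only normal forms and conjugacy in free products and HNN extensions [LS], and elementary Bass–Serre theory [S].

## 2. Centralizing extensions

A *lattice* is a group $\mathbb Z^d$, with *weight* $|x|=\log_2(1+\|x\|_1)$. Weight is subadditive and is at least 1 on nonzero vectors. A fixed injective affine map changes it by a bounded amount.

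The symbol $\lesssim$ hides a multiplicative constant. Whenever we say *short*, a number $n\ge1$ is understood, and short means of weight $\lesssim n$. Constants in conclusions depend only on the construction and on the constants in the hypotheses. An assumption that something is not short refers to a sufficiently large constant.

We will build groups $1=S_0\le S_1\le\dots\le S_{18}=S$ of the form
$$S_k=\langle S_{k-1},\,A_u^k\mid [A_u^k,H_u^k]=1\rangle .$$
Here $u$ ranges over a finite set, $A_u^k$ is a lattice, and $H_u^k\le S_{k-1}$ is finitely generated. Thus $S$ is finitely presented. Nonzero elements of $A_u^k$ are *letters of level $k$*. The weight $|g|$ is the least total weight of a word in letters that represents $g$.

Killing letters defines the following homomorphisms, none of which increases weight:

- the retraction $S\to S_k$, written $g\mapsto g_{[k]}$;
- the map $\chi_k:S\to\ast_uA_u^k$;
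- the abelianization $\mathrm{ab}:S\to\bigoplus_{u,k}A_u^k$.

When working in $S_k$ we write $\bar g=g_{[k-1]}$.

A *site* of level $k$ is a coset $sH_u^k\subseteq S_{k-1}$, labelled by $u$. It is short if it has a short representative. The kernel $N_k$ of $S_k\to S_{k-1}$ is the free product of the groups $sA_u^ks^{-1}$, one for each site. Write $g=\phi_k(g)\bar g$ for $g\in S_k$.

Given a word for $g$, the element $\phi_k(g)$ is the product of its level-$k$ letters, where a letter of $A_u^k$ preceded by the prefix $p$ is placed at the site $\bar pH_u^k$. The sites of the reduced form of $\phi_k(g)$ occur, in order, among these sites. So if $g$ is short, then this reduced form has weight $\lesssim n$ and all its sites are short.

**Lemma 3.** *Let $g,g'\in S_k$ be short and conjugate. After conjugating each by a short element, either both lie in $S_{k-1}$ and are conjugate there, or they are conjugate by an element of some $H_u^k$.*

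*Proof.* Use the Bass–Serre tree with vertex groups $S_{k-1}$ and $H_u^k\times A_u^k$, and edge groups $H_u^k$. A word for $g$ traces a path from the base vertex $o$ to $go$. The vertices and edges of this path are cosets represented by prefixes of the word.

If $g$ is hyperbolic, the path contains a full period of its axis, and likewise for $g'$. Let $\gamma g\gamma^{-1}=g'$. After multiplying $\gamma$ by a power of $g'$, we have $\gamma pH_u^k=p'H_u^k$ for some prefixes $p,p'$. This gives the second alternative.

If $g$ is elliptic, the path contains a fixed vertex. So we may assume that each of $g,g'$ lies in $S_{k-1}$ or in some $(H_u^k\times A_u^k)\setminus H_u^k$. If both lie in $S_{k-1}$, use the retraction. An element of the second kind fixes only one vertex. In that case the conjugator lies in $H_u^k\times A_u^k$, and its $A_u^k$-component can be dropped. ∎

## 3. The construction

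### Systems

A *system* consists of the following data.

- A finite bipartite simple graph $B$ without 4-cycles, with vertex classes $V_0,V_1$. Subscripts of $V$ are read modulo 2.
- A decomposition $B=P_0\cup P_1\cup P_2$ into connected subgraphs that pairwise meet exactly in one vertex $q\in V_0$.
- A lattice $A_u$ for each vertex $u$.
- An injective affine map $\iota_e:A_v\to A_u$ for each edge $e=uv$ with $v\in V_1$.

Elements of $\bigsqcup A_u$ are *configurations*. The configuration graph $\Gamma$ has an arc over $e$ joining $x$ to $\iota_e(x)$, for each $e$ and each $x\in A_v$. **We require that $\Gamma$ is a forest.**

### A groupoid

Let $\Phi$ be the groupoid on the vertices of $B$ with generators $m(e,x):u\to v$ and relations
$$m(e,x)\,m(e,x')^{-1}m(e,x'')=m(e,x-x'+x'').$$
We compose from left to right. The generators and their inverses are *crossings*. Each traverses an arc of $\Gamma$, so it has a start configuration and an end configuration.

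For $x\ne0$, the loops $m(e,x)m(e,0)^{-1}$ and $m(e,x)^{-1}m(e,0)$ are *turns* along $e$. Crossings and turns are *moves*, and have weight $|x|$. The turns along $e$ at an endpoint $u$, together with the identity, form a lattice $T_{e,u}$. Put
$$U_u=\ast_{e\ni u}T_{e,u}.$$
Define a homomorphism $\pi:U_u\to A_u$ by $\pi(mm'^{-1})=\operatorname{start}(m)-\operatorname{start}(m')$ for crossings $m,m'$ leaving $u$ along the same edge.

The groupoid $\Phi$ is the free product of the groupoids of the individual edges. So each arrow has a unique *reduced form*, a product of moves in which consecutive moves use different edges. Write it as
$$w=\lambda_0m_1\lambda_1\cdots m_r\lambda_r,$$
where the $m_i$ are crossings and $\lambda_i\in U_{u_i}$.

At *stop* $i$, let $c_i^-$ be the end of $m_i$ and $c_i^+$ the start of $m_{i+1}$, with $c_0^-=c_r^+=0$. The *charge* of the stop is $d_i=c_i^+-c_i^-+\pi(\lambda_i)$. The stop is *smooth* if $\lambda_i=1$ and $c_i^-=c_i^+$, and *rough* otherwise. Put
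$$\nu(w)=\sum_i(|d_i|+|\lambda_i|),\qquad \|w\|=\sum_{i\text{ rough}}(|c_i^-|+|\lambda_i|+|c_i^+|).$$

A *run* is a reduced product of crossings whose interior stops are smooth. Runs are the non-backtracking paths in $\Gamma$, so a nonempty run is never closed.

### The tower

For $1\le k\le17$ we define $S_k$ together with a functor $\rho_k:\Phi\to S_k$, starting from the trivial functor $\rho_0$. For $u\in V_k$, let $A_u^k=\{c^{(k)}:c\in A_u\}$ be a copy of $A_u$, and put
$$H_u^k=\rho_{k-1}(U_u).$$
For a crossing $m$ that starts at $c\in A_u$ with $u\in V_k$, put
$$\rho_k(m)=c^{(k)}\rho_{k-1}(m).$$
This respects the relations of $\Phi$, because $A_u^k$ commutes with $\rho_{k-1}(mm'^{-1})$ and the start of a crossing is affine in $x$.

Write $\rho=\rho_{17}$. Let $L$ be the image under $\rho$ of the loops at $q$, and let $\Psi_i$ be the image of those lying in $P_i$. At level 18 we take, for $i=1,2$,
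$$A_i^{18}=\langle y_i\rangle\cong\mathbb Z,\qquad H_i^{18}=L_i=\langle\Psi_0,\Psi_i\rangle .$$

### First properties

For $c\in A_u$, let $\sigma_k(c)=c^{(j)}c^{(j-2)}\cdots$, the product over all levels $j\le k$ with $u\in V_j$, in descending order. Write $\sigma=\sigma_{17}$. A crossing or run from $c$ to $c'$ has image $\sigma_k(c)\sigma_k(c')^{-1}$. Hence
$$\rho_k(w)=\prod_{i\text{ rough}}\sigma_k(c_i^-)^{-1}\rho_k(\lambda_i)\sigma_k(c_i^+),\qquad |\rho_k(w)|\lesssim\|w\|.\tag{1}$$

Let $p$ be a prefix of the reduced form of $w$. Let $c$ be the start of the next move if that move is a crossing, and let $c=0$ otherwise. Truncating the product in (1) gives
$$|\rho(p)\sigma(c)|\lesssim\|w\|.\tag{2}$$

The next two facts follow directly from the definition of $\rho_k$.

**(3)** If $u\in V_{k+1}$, $\lambda\in U_u$ and $j\ge k\ge1$, then $\chi_k\rho_j(\lambda)$ is a reduced word with one letter for each turn of $\lambda$. A turn along $uv$ gives a letter of $A_v^k$ of comparable weight.

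**(4)** If $\tau$ is a turn along $e$, then $\mathrm{ab}\,\rho_k(\tau)$ has exactly one nonzero component at each level $j\le k$. It lies in $A_u^j$, where $u$ is the endpoint of $e$ in $V_j$, and its weight is comparable to $|\tau|$.

To compute $\phi_k(\rho_k(w))$, split each turn of $w$ at a vertex outside $V_k$ into two crossings. In the resulting word, call a stop a *$k$-mark* if it lies in $V_k$ and has nonzero charge. Each split turn contributes one mark, whose charge has weight comparable to that of the turn.

Then $\phi_k(\rho_k(w))$ is the product of the charges of the $k$-marks. A mark at $u$ preceded by $p$ is placed at the site $\rho_{k-1}(pU_u)$.

The *gap* between consecutive marks is the subword from the crossing that leaves the first to the crossing that enters the second. It is reduced, so it lies in no $U_u$. If $\rho_{k-1}$ is faithful, consecutive marks therefore have different sites, and the product of charges is reduced. Using two successive levels, we obtain:

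**(5)** If $\rho_{k-1}$ and $\rho_{k-2}$ are faithful, then every word for $\rho_k(w)$ has weight $\gtrsim\nu(w)$ in levels $k-1$ and $k$ together.

## 4. Lengths and overlaps

**Lemma 4.** *The functor $\rho_k$ is faithful for $k\ge4$.*

*Proof.* By retraction it suffices to treat $k=4$. We use the following observation twice. If $\rho_k(w)=1$ and $w$ has $k$-marks, then two consecutive marks have the same site. Their gap $z$ is then a loop at some $u\in V_k$ with $\rho_{k-1}(z)\in\rho_{k-1}(U_u)$.

Suppose that $w$ is a nontrivial loop with $\rho_4(w)=1$. If it has 4-marks, replace it by $z\lambda$, with $\lambda\in U_u$ chosen so that $\rho_3(z\lambda)=1$. In either case we now have a nontrivial loop $w$ with $\rho_3(w)=1$. It has no turns at $V_1$, and has zero charge at each interior stop in $V_0$.

If $w$ has no 3-marks, then it is a run from some $c$ to some $c'$ with $\sigma_3(c)=\sigma_3(c')$. This forces $c=c'$, which is impossible.

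Otherwise we obtain a gap $z=m_1\cdots m_r$ that is a loop at some $v\in V_1$, with $\rho_2(z)=\rho_2(\lambda)$ for some $\lambda\in U_v$. This gap has no turns, its stops $2,\dots,r-2$ are smooth, and $r\ge6$ because $B$ has no shorter cycles.

We have $\chi_2\rho_2(z)=d_1^{(2)}d_{r-1}^{(2)}$. By (3), $\lambda=\tau\tau'$, where $\tau,\tau'$ are trivial or are turns along the edges of $m_1,m_r$ respectively. Absorbing their inverses into $m_1$ and $m_r$, we may assume that $\rho_2(z)=1$.

Now $\chi_1$ shows that $m_1$ starts where $m_r$ ends. The map $\chi_2$ leaves two possibilities. If $d_1=d_{r-1}=0$, then $z$ is a closed run. Otherwise stops $1$ and $r-1$ lie at the same vertex and $d_1+d_{r-1}=0$. Then $m_r=m_1^{-1}$, and $m_2\cdots m_{r-1}$ is a closed run. Both are impossible. ∎

Consequently $L=\Psi_0*\Psi_1*\Psi_2$. We identify elements of $L$ with loops at $q$.

**Lemma 5.** *Let $8\le k\le17$. If a word for $\rho_k(w)$ has total weight at most $n$ in levels $k-3,\dots,k$, then $\|w\|\lesssim n+1$.*

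*Proof.* By (5), $\nu(w)\lesssim n$. In particular there are $\lesssim n$ rough stops. Since $c_i^+=c_i^-+d_i-\pi(\lambda_i)$, it suffices to bound the sum of $|m_i|$ over the rough stops $i\ge1$.

Fix $j\in\{k-1,k\}$. The sites of the $j$-marks occur, in order, among the sites of the level-$j$ letters of the given word. Cut the word at those letters and project the pieces to $S_{j-1}$. They represent $\rho_{j-1}(w_0),\dots,\rho_{j-1}(w_t)$ for a factorization $w=w_0\cdots w_t$. This factorization cuts $w$ at each $j$-mark, using some factorization $\lambda=\lambda'\lambda''$ in $U_u$ of the element at that mark. By Lemma 4 and (5),
$$\sum_s(\nu(w_s)+1)\lesssim n+1.\tag{6}$$

In any reduced word $z$, the last two crossings have weight $\lesssim\nu(z)+1$. To see this, solve the last two charge equations backwards. Now let $i\ge1$ be a rough stop of $w$.

*Case $d_i\ne0$.* Choose $j$ with $u_i\in V_j$, and let $z,z'$ be the pieces before and after the cut at this stop. Write $m_i\lambda'=\tilde m\tilde\lambda$ in reduced form. The previous cut can alter only a crossing that leaves $V_j$, so $\tilde m$ is the last crossing of $z$.

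The piece $z'$ begins with $\tilde\lambda^{-1}(\tilde m^{-1}m_i)\lambda_i$. Here $\tilde m^{-1}m_i$ is trivial, or is a turn whose neighbouring moves use other edges and which therefore survives in the reduced form of $z'$. Hence $|m_i|\lesssim\nu(z)+\nu(z')+1$.

*Case $d_i=0$ and $\lambda_i\ne1$.* If $d_{i-1}\ne0$, then
$$|m_i|\lesssim|c_{i-1}^-|+|d_{i-1}|+|\lambda_{i-1}|+1,$$
and $c_{i-1}^-$ is zero or is controlled by the first case. If $d_{i-1}=0$, choose $j$ with $u_i\notin V_j$, and let $z$ be the piece that ends at the mark of the first turn of $\lambda_i$. There is no cut at stop $i-1$, so $m_i$ is the last crossing but one of $z$. Hence $|m_i|\lesssim\nu(z)+1$.

Each piece has been used a bounded number of times, so (6) completes the proof. ∎

Call an arrow $w$ short if $\|w\|\lesssim n$. By (1) and Lemma 5, this is equivalent to $\rho_k(w)$ being short for any one $k\in[8,17]$. The first and last moves of a short arrow are short.

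**Lemma 6.** *Suppose that $\rho_k(w)=g\rho_k(w')g'$, where $g,g'\in S_k$ are short and $w,w'$ start at $u,u'$. Call $g$ "$j$-legal" if $g_{[j]}=\rho_j(\alpha)$ for some arrow $\alpha:u\to u'$.*

*(a) If $g$ is not $(k-1)$-legal, then $\rho_k(w)=h\rho_{k-1}(w)h'$ with $h,h'$ short.*

*(b) If $k\ge12$ and $w$ is not short, then $g$ is $(k-4)$-legal and $w=\alpha w'\beta$ with $\alpha,\beta$ short.*

*Proof.* (a) All sites of $\phi_k(\rho_k(w))$ have the form $\rho_{k-1}(pU_v)$ with $p$ starting at $u$. By hypothesis, none of the sites contributed by $w'$ to the right-hand side has this form. Kill the free factors of $N_k$ at all sites not of this form. We obtain
$$\rho_k(w)=\tilde g\,\rho_{k-1}(w')\,\tilde g',$$
where $\tilde g,\tilde g'$ arise by deleting some level-$k$ letters from short words for $g,g'$. Now substitute $\rho_{k-1}(w')=\bar g^{-1}\rho_{k-1}(w)\bar g'^{-1}$.

(b) If $g$ is not $(k-4)$-legal, apply (a) at four successive levels. This gives $\rho_k(w)=h\rho_{k-4}(w)h'$ with $h,h'$ short, so $w$ is short by Lemma 5. Hence $g_{[k-4]}=\rho_{k-4}(\alpha)$. Put $\beta=w'^{-1}\alpha^{-1}w$. Then $\rho_{k-4}(\beta)=g'_{[k-4]}$, and $\alpha,\beta$ are short by Lemma 5. ∎

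**Lemma 7.** *Let $s,s'\in S_{17}\setminus L$ be short, and let $w$ be a loop at $q$ with $\rho(w)sL=s'L$. Then $w=\alpha\lambda\beta$, where $\alpha,\beta$ are short and $\lambda\in U_u$ for some $u\in V_1$.*

*Proof.* If $w$ is short, we can take $\lambda=1$. Assume it is not, and write $\rho(w)=s'\rho(w')s^{-1}$ with $w'$ a loop at $q$. Then $s$ is $j$-legal exactly when $s'$ is. By Lemma 6(b), the least $k$ for which they are not $k$-legal satisfies $14\le k\le17$.

Multiply $s,s'$ on the right by short elements of $L$ so that $s_{[k-1]}=s'_{[k-1]}=1$. Then $w'=w$ by Lemma 4.

The nontrivial elements $\rho_{k-1}(w)s_{[k]}\rho_{k-1}(w)^{-1}$ and $s'_{[k]}$ are now conjugate in the free product $N_k$, so they share a site. Thus
$$\rho_{k-1}(w)=h'\rho_{k-1}(\lambda)h^{-1}$$
with $h,h'$ short, $\lambda\in U_u$ and $u\in V_k$. Lemma 6(b) gives $w=\alpha\lambda\beta$ with $\alpha,\beta$ short.

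If $k<17$, then Lemma 6(a) at level $k+1$ shows that $\chi_{k+1}\rho(w)$ is short. By (3), $\lambda$ and hence $w$ would be short. So $k=17$ and $u\in V_1$. ∎

## 5. Shortening conjugators

**Lemma 8.** *Let $1\le j\le18$. Let $D$ be either $A_u^k$ with $k\le j$, or $\rho_k(T_{e,u})$ with $k\in\{j-1,j\}\cap[1,17]$. Suppose that $h\in D$, $g\in S_j$, and both $g$ and $hgh^{-1}$ are short. Then $h$ is short or $g$ centralizes $D$.*

*Proof.* We use induction on $j$. The groups $\rho_k(T_{e,u})$ for the two endpoints of $e$ are conjugate by a fixed element, so we may assume $u\in V_k$ in that case.

Suppose $h$ is not short. By (4), either $\bar D=1$ or $\bar h$ is not short. By induction, $\bar g$ centralizes $\bar D$.

*Claim. If $\omega$ and $\bar h\omega$ are short sites of level $j$, then $\bar D$ fixes $\omega$.*

Assume $\bar D\ne1$. Write $\omega=sH$ and $\bar hs=s'\rho_{j-1}(w)$, with $s,s'$ short and $\rho_{j-1}(w)\in H$. It suffices to find a short $t$ such that
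$$t^{-1}\bar Dt\le H\quad\text{and}\quad \bar h(st^{-1})\bar h^{-1}\text{ is short}.\tag{7}$$
Indeed, $st^{-1}$ then centralizes $\bar D$ by induction, and so $\bar Ds=st^{-1}\bar Dt\subseteq sH$.

Suppose $j\le17$, so that $w\in U_v$ with $v\in V_j$. The element $\chi_{j-1}(\bar h)$ has at most one letter. By (3), $w$ is therefore a single turn $\tau\in T_{e',v}$ up to short factors in $U_v$, which we absorb into $s,s'$.

Now $\mathrm{ab}(\bar h)$ and $\mathrm{ab}\,\rho_{j-1}(\tau)$ differ by a short vector. By (4), their nonzero components lie in the same lattices. If $j=2$, it follows that $\bar D=\rho_1(T_{e',v})$, a lattice of level 1. If $j\ge3$, it follows that $\bar D=\rho_{j-1}(T_{e,u})$ with $e=e'$. In both cases $\rho_{j-1}(T_{e',v})=t^{-1}\bar Dt$ with $t$ bounded. Moreover $\rho_{j-1}(\tau)=t^{-1}h't$, where $h'\in\bar D$ and $h'\bar h^{-1}$ is short. This gives (7).

Suppose $j=18$, so that $H=L_i$ and $\bar D=D$. If $D=A_u^k$, apply Lemma 5 to levels $5,\dots,8$ or $14,\dots,17$, choosing a range that avoids $k$. It shows that $w$, and hence $h$, is short. So $h=\rho(\tau)$ for a turn $\tau$ along $e$. Lemma 6(b) gives $w=\alpha\tau\beta$ with $\alpha,\beta$ short.

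The moves of $\alpha,\beta$ next to $\tau$ are short, so they cannot cancel it. The reduced form of $w$ therefore uses $e$ and every edge used by $\beta$. These edges must lie in $P_0\cup P_i$, and $t=\rho(\beta)$ satisfies (7). The claim is proved.

Write $h=\psi\bar h$ and $g=\phi\bar g$. Either $D\le S_{j-1}$ and $\psi=1$, or $\psi$ is a single letter, not short, at the site $\omega_0=H_u^j$. In the latter case $\bar D$ fixes $\omega_0$ and $\bar g\omega_0$. We have
$$\phi_j(hgh^{-1})=\psi\cdot\bar h\phi\bar h^{-1}\cdot\bar g\psi^{-1}\bar g^{-1}.$$
So $\bar h$ carries every site of $\phi$, apart from these two possible exceptions, to a short site. By the claim, $\bar D$ fixes all sites of $\phi$ and hence centralizes $\phi$.

If $\psi=1$, we are done. Otherwise the displayed product can have weight $\lesssim n$ only if $\bar g\omega_0=\omega_0$ and $\phi\in A_u^j$. Then $g$ centralizes both $A_u^j$ and $\bar D$, and so it centralizes $D$. ∎

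Call $\lambda\in U_u$ *thin* if $\lambda=\alpha\tau\beta$, where $\alpha,\beta\in U_u$ are short and $\tau$ is a turn or is trivial.

**Lemma 9.** *Let $1\le k\le16$ and $u,u'\in V_{k+1}$. Suppose that $\rho_k(\lambda)s=s'\rho_k(\lambda')$, where $\lambda\in U_u$ is not thin, $\lambda'\in U_{u'}$, and $s,s'\in S_k$ are short. Then $u=u'$ and $s\in\rho_k(U_u)Z$. Here $Z=A_u^1$ if $k=2$, and $Z=1$ otherwise. The group $Z$ centralizes $\rho_k(U_u)$.*

*Proof.* The last assertion holds because $A_u^1\le H_v^2$ for every neighbour $v$ of $u$.

The words $\phi_k(\rho_k(\lambda))$ and $\phi_k(\rho_k(\lambda'))$ are reduced, with one letter per turn. The first is obtained from a translate of the second by multiplying on both sides by words of weight $\lesssim n$. Since $\lambda$ is not thin, two consecutive letters of the second survive in the first, possibly with altered values.

Let $p,p'$ be the prefixes of $\lambda,\lambda'$ that end between these two letters. Then $\rho_k(p)$ and $s'\rho_k(p')$ have the same $N_k$-component, so
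$$z=\rho_k(p)^{-1}s'\rho_k(p')\in S_{k-1}.$$
The labels $v_1\ne v_2$ of the two sites are common neighbours of $u$ and $u'$. As $B$ has no 4-cycles, $u=u'$.

Let $m_i$ be a crossing from $u$ to $v_i$. Equality of the sites means that $z$ fixes $\rho_{k-1}(m_iU_{v_i})$. Thus $z=\rho_{k-1}(m_i\lambda_im_i^{-1})$ with $\lambda_i\in U_{v_i}$, for $i=1,2$.

If $k=1$, then $z=1$. If $k\ge2$, then $\chi_{k-1}(z)\in A_u^{k-1}$, because $u$ is the only common neighbour of $v_1$ and $v_2$. For $k=2$ this says that $z\in Z$.

For $k\ge3$, (3) now shows that $\lambda_i$ is trivial or a turn along $uv_i$. So $\chi_{k-2}(z)$ lies in both $A_{v_1}^{k-2}$ and $A_{v_2}^{k-2}$, and (4) gives $\lambda_i=1$.

In every case $z\in Z$. Hence $s'$, and therefore $s$, lies in $\rho_k(U_u)Z$. ∎

**Lemma 10.** *Suppose either that $k\le16$ and $u\in V_{k+1}$, or that $k=17$ and $u\in V_1$. If short elements $g,g'\in S_{k+1}$ satisfy $g'=\rho_k(\lambda)g\rho_k(\lambda)^{-1}$ with $\lambda\in U_u$, then they have a short conjugator.*

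*Proof.* The case $k=0$ is trivial. If $\lambda=\alpha\tau\beta$ is thin, Lemma 8 shows that $\tau$ is short or can be omitted.

Assume that $\lambda$ is not thin. We will show that $g=\rho_k(\lambda_0)z$, where $\lambda_0\in U_u$, and $z$ centralizes $\rho_k(U_u)$ and is killed by $\chi_{\min(k,16)}$. Then $g'=\rho_k(\lambda\lambda_0\lambda^{-1})z$, and (3) shows that $\lambda_0$ and $\lambda\lambda_0\lambda^{-1}$ are short. In the free product of abelian groups $U_u$ they have a short conjugator, which proves the lemma.

Let $k\le16$. Lemma 9 gives $\bar g\in\rho_k(U_u)Z$. Also $\rho_k(\lambda)$ carries each site of $\phi_{k+1}(g)$ to a site of $\phi_{k+1}(g')$. By Lemma 9 again, each such site is fixed by $\rho_k(U_u)$. So $g$ has the required form.

Let $k=17$. We first observe:

$(*)$ If $t\in S_{17}$ and $\rho(\lambda)t\rho(\lambda)^{-1}$ are both short, then $t\in A_u^{17}\times H_u^{17}=A_u^{17}\times\rho(U_u)$.

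Indeed, Lemma 9 at level 16 gives $\bar t\in H_u^{17}$. The element $\phi_{17}(\rho(\lambda))$ is supported at the site $H_u^{17}$. So $\rho_{16}(\lambda)$ would carry any other site of $\phi_{17}(t)$ to a short site, and Lemma 9 excludes this.

In particular $(*)$ applies to $g_{[17]}$. It remains to show that $\rho(U_u)$ fixes each site $sL_i$ of $\phi_{18}(g)$.

We have $\rho(\lambda)s=s'\rho(w)$ with $s,s'$ short and $w\in L_i$. Lemma 6(b) gives $w=\alpha\lambda\beta$ with $\alpha,\beta$ short. By $(*)$, the element $t=s\rho(\beta)^{-1}$ normalizes $\rho(U_u)$.

Since $\lambda$ is not thin, no crossing of $\alpha$ or $\beta$ disappears when $\alpha\lambda\beta$ is reduced, and some edge at $u$ remains in use. Since $u\ne q$, all edges at $u$ lie in the same one of $P_0,P_1,P_2$. Hence $\rho(\beta^{-1}U_u\beta)\le L_i$, and $\rho(U_u)s=t\rho(U_u\beta)\subseteq sL_i$. ∎

By Lemmas 3 and 10 and induction on the level, **short conjugate elements of $S_{17}$ have a short conjugator.**

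## 6. The last level

For $c\in A_q$, let $\kappa(c)$ be the least weight of a configuration joined to $c$ by a path in $\Gamma$ over $P_0$. Put
$$F(n)=\sup\{\kappa(c):c\in A_q,\ \text{the component of $c$ in $\Gamma$ contains a configuration of weight}\le n\}.$$

**Lemma 11.** *Let $\Lambda$ be $L_1$, $L_2$ or $\Psi_0$. Short elements $z,z'\in\Lambda$ that are conjugate in $\Lambda$ have a short conjugator in $\Lambda$.*

*Proof.* Assume $z\ne1$. Cyclic reduction in a free product leaves two cases.

In the first case the reduced forms are $z=p\tau p^{-1}$ and $z'=p'\tau'p'^{-1}$. The turns $\tau,\tau'$ are equal or are conjugate by $m(e,0)^{\pm1}$, and $p,p'$ are short by (2).

In the second case the cyclically reduced forms have at least two moves and are cyclic permutations of each other. The reduced forms of $z^2$ and $z'^2$ each contain a full period. So they have prefixes $p,p'$, followed by the same move, with $p^{-1}zp=p'^{-1}z'p'$. We may use the same $c$ in (2) for both prefixes. Hence
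$$\rho(p'p^{-1})=(\rho(p')\sigma(c))(\rho(p)\sigma(c))^{-1}$$
is short. ∎

**Proposition 12.** *Conjugate elements of $S$ of weight at most $n$ have a conjugator of weight $\lesssim n+F(Cn)$, for a constant $C$.*

*Proof.* By Lemma 3 and Section 5, we may assume that $g,g'$ are short and $lgl^{-1}=g'$ with $l\in L_1$. The case $l\in L_2$ is symmetric.

Let $\Omega$ consist of the site $L_1$, the sites of $\phi_{18}(g)$, and the images of all these under $\bar g$. For each $\omega\in\Omega$ we can write $\omega=sL_i$ and $l\omega=s'L_i$ with $s,s'$ short. If some such $s$ is not in $L$, Lemmas 7 and 10 give a short conjugator. So assume that they all lie in $L$.

Write the reduced forms as $s=pr$ and $s'=p'r'$, where $p,p'$ are the maximal prefixes in $L_1$.

$(**)$ If $r\notin L_i$, then $l$ is short.

Indeed, $r$ then begins with a $\Psi_2$-syllable that right multiplication by $L_i$ cannot change. So $p'=lp$, and $r,r'$ begin with the same move. As in Lemma 11, (2) shows that $l=p'p^{-1}$ is short.

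If $\Omega=\{L_1\}$, then $g\in\langle y_1\rangle\times L_1$, and Lemma 11 applies. In view of $(**)$, the remaining case is that some $\omega\in\Omega$ has $i=2$ and $r,r'\in L_2$.

Let $c\in A_q$ be the configuration attached to the prefix $p$ of $s$ in (2). If $c\ne0$, follow $s$ onward to the next rough stop, or to its end. This joins $c$ in $\Gamma$ to a short configuration. So in all cases $\kappa(c)\le F(Cn)$.

Let $\eta\in\Psi_0$ be the run from $c$ to a configuration realizing $\kappa(c)$, followed by a bounded arrow back to $q$. By (2), $p\eta$ has weight $\lesssim n':=n+F(Cn)$. Choose $\eta'$ for $p'$ in the same way.

Conjugate $g$ and $g'$ by $p\eta$ and $p'\eta'$, and translate $\Omega$ accordingly. Now $\Omega$ contains $L_1$ and $L_2$, and $l\in L_1\cap L_2=\Psi_0$. The elements $g,g'$ and the sites in $\Omega\cup l\Omega$ are short with respect to $n'$.

If $\Omega$ contains a third site $sL_j$, apply $(**)$ with $L_j$ in the role of $L_1$. This gives $|l|\lesssim n'$. Otherwise $g\in\langle y_1,y_2\rangle\times\Psi_0$, and Lemma 11 applies. ∎

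## 7. The group $G$

We now turn weight into ordinary word length. For each of the finitely many lattices $A=A_u^k$, add a Baumslag–Solitar stable letter:
$$G=\langle S,\,b_A\mid b_Axb_A^{-1}=2x\ \ (x\in A)\rangle .$$
This group is finitely presented. Write $|\cdot|_G$ for word length with respect to the standard bases of the lattices and the letters $b_A$. Binary expansion gives $|g|_G\lesssim|g|$ for $g\in S$.

Conversely, take a word of length $n$ and remove Britton pinches, replacing each pinch by one lattice element. By induction, using $\mathrm{ab}$, an element that replaces an original subword of length $t$ has $\ell^1$-norm at most $2^t$. We obtain a reduced form
$$g_0b_1g_1\cdots b_rg_r,\qquad r+\sum|g_i|\lesssim n,\tag{8}$$
where $g_i\in S$ and each $b_i$ is a stable letter or its inverse. In particular, $|g|$ and $|g|_G$ are comparable on $S$.

**Proposition 13.** $\mathrm{CL}_G\preceq F$.

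*Proof.* Let $g,g'$ be conjugate, of length at most $n$. Argue on the Bass–Serre tree of $G$ as in Lemma 3. After conjugating by prefixes, either $g,g'\in S$, or they are hyperbolic and conjugate by an element of a lattice.

Suppose $g,g'\in S$. If they are conjugate in $S$, use Proposition 12. Otherwise they are conjugate in $S$ to nonzero lattice elements $x,x'$, which are related by a chain of doublings, halvings and conjugations in $S$. Lattice elements that are conjugate in $S$ are equal, as $\mathrm{ab}$ shows. So $x=\mathrm{ab}(g)$ and $x'=\mathrm{ab}(g')=2^jx$ are short, and $|j|\lesssim n$. Use Proposition 12 twice, together with $b_A^j$.

Suppose instead that $xg=g'x$ with $x\in A$, and write $g,g'$ as in (8). Britton's lemma gives lattice elements $x_i,x_i'$ with
$$x_0=x_r'=x,\qquad x_ig_i=g_i'x_i',\qquad x_i'b_{i+1}=b_{i+1}x_{i+1}.$$
Applying $\mathrm{ab}$ shows that each $x_i'-x_i$ is short. It also gives $x_i'=2^{j_i}x+\delta_i$, where $|j_i|\le r$ and $\delta_i$ is a rational vector of norm $2^{O(n)}$. If $j_r\ne0$, it follows that $x$ is short.

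Suppose $j_r=0$ and $x$ is not short. Then no $x_i$ is short, all $x_i,x_i'$ lie in $A$, and all $b_i$ equal $b_A^{\pm1}$. Each $x_ig_ix_i^{-1}$ is short, so each $g_i$ centralizes $A$ by Lemma 8. Hence $2^rA$ centralizes $g$. Reducing $x$ modulo $2^rA$ gives a short conjugator. ∎

For the lower bound, fix vertices $u_i\in V_0\cap P_i$ other than $q$, and arrows $t_i:u_i\to q$ in $P_i$, for $i=1,2$. For $c_i\in A_{u_i}$ put
$$s_i=\sigma(c_i)^{-1}\rho(t_i),\qquad s=s_2^{-1}s_1,\qquad g(c_1,c_2)=y_1s^{-1}y_2s .$$
This element has length $\lesssim|c_1|+|c_2|+1$.

**Lemma 14.** *(a) Suppose $c\in A_q$ is joined to $c_i$ over $P_i$, for $i=1,2$. Then $g(c_1,c_2)$ is conjugate to $y_1y_2$, and every conjugator $\gamma\in G$ satisfies $\kappa(c)\lesssim|\gamma|_G+|c_1|+1$.*

*(b) If $g(c_1,c_2)$ is conjugate to $y_1y_2$ in $G$, then $c_1$ and $c_2$ lie in the same component of $\Gamma$.*

*Proof.* Suppose $\gamma g(c_1,c_2)\gamma^{-1}=y_1y_2$. The map $\mathrm{ab}$ shows that $y_1y_2$ is not conjugate in $S$ into a lattice. So it fixes only one vertex of the tree of $G$, and $\gamma\in S$. Conjugacy in the free product $N_{18}$ shows that $\bar\gamma$ carries the sites $L_1,s^{-1}L_2$ to $L_1,L_2$. Thus
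$$\bar\gamma\in L_1\cap L_2s.\tag{9}$$

(a) Let $R_i$ be the run from $c$ to $c_i$, and put $l_i=\rho(R_it_i)=\sigma(c)s_i\in\Psi_i$. Then $s=l_2^{-1}l_1$, so $l_1$ is a conjugator. By (9), every conjugator has $\bar\gamma=\eta l_1$ with $\eta\in\Psi_0$.

If $R_1$ has no more moves than $t_1$, then $\kappa(c)\le|c|\le|c_1|+O(1)$. Otherwise the first crossing of $R_1$ survives in the reduced form of $\eta l_1$. Go back from that crossing to the nearest rough stop, or to the initial stop. This joins $c$ over $P_0$ to a configuration of weight at most $\|\eta l_1\|$. Lemma 5 gives the bound.

(b) By (9), $s\in L$. So $\sigma(c_2)\sigma(c_1)^{-1}=\rho(w)$ for an arrow $w:u_2\to u_1$. Suppose that $c_1,c_2$ lie in different components. Add a vertex to $V_1$, adjacent to $u_1$ and $u_2$, with the zero lattice mapped to $c_1$ and $c_2$.

The new graph $B$ has no 4-cycles, and the new $\Gamma$ is a forest. So Lemma 4, which does not use the decomposition of $B$, applies to the new tower. The old $S_{17}$ maps naturally to the new one. There $w$ has the same image as the new run from $c_2$ to $c_1$, contradicting Lemma 4. ∎

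## 8. Proof of Theorem 1

### Programs as systems

Encode a string $a_1\cdots a_r\in\{1,2\}^*$ by $\sum a_i4^{i-1}$. The weight of this integer is comparable to $r$. We use deterministic programs with finitely many integer registers and the following instructions:

- jump;
- push $i\in\{1,2\}$, which replaces $x$ by $4x+i$;
- pop, which branches on the cases $x=0$, $x=4x'+1$ and $x=4x'+2$, and in the last two cases replaces $x$ by $x'$;
- copy, which replaces $(x,0)$ by $(x,x)$.

If no case applies, the program is stuck. These programs simulate multi-stack machines, and hence Turing machines. On every integer, pushing strictly increases the absolute value, and popping a letter strictly decreases it.

Let $V_0$ be the set of control states, each carrying its lattice of register values. Each branch of an instruction is given by two injective affine maps from a lattice, one to the source state and one to the target state. Make that branch a vertex of $V_1$. Inserting jumps makes the resulting graph simple and free of 4-cycles.

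Orient $\Gamma$ in the direction of computation. Each configuration has at most one outgoing arc. So two configurations are connected exactly when their forward orbits meet, and $\Gamma$ is a forest if no orbit is periodic. We must control all configurations, including those not reached from a proper input.

For a stack machine $M$, define a subroutine $\mathrm{Try}(M;\text{input};t)$ as follows.

1. Check that the work registers are zero. By copying and popping, check that the input registers and $t$ encode strings. Get stuck if a check fails.
2. Copy the input to the work registers of $M$, and copy $t$ to a clock.
3. Simulate $M$, popping the clock before each step, until $M$ accepts, $M$ rejects, or the clock is empty.
4. Pop the clock and the work registers until they are zero, and return the outcome.

This subroutine never changes its input or $t$. From any configuration, it returns or gets stuck after finitely many steps. If it is entered at the beginning and returns, then its arguments are strings and its outcome is correct. If it is entered at the beginning on strings, with zero work registers, then it does return.

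### The program for $W$

Choose a machine $M$ that accepts $a$ exactly when $\mu(a)<\infty$, and that then takes at least $\mu(a)$ steps. Choose a machine $M'$ that accepts a pair of strings $(a,m)$ exactly when $\mu(a)<\operatorname{len}(m)$. Both exist because $W$ is recursively enumerable. Let $A_q=\mathbb Z^2$.

The parts $P_1$ and $P_2$ are two copies of the following loop, with initial states $u_1,u_2$.

> Call $\mathrm{Try}(M;a;t)$. On timeout, push 1 onto $t$ and repeat. On acceptance, go to $(a,t)\in A_q$. On rejection, stop.

The part $P_0$ starts from $(a,m)\in A_q$, with its other registers zero.

> Call $\mathrm{Try}(M';a,m;t)$. On timeout, push 1 onto $t$ and repeat. On acceptance, empty $t$, pop one letter from $m$, and repeat. On rejection, stop.

Each pass through the first loop increases the absolute value of $t$. Each pass through the second either decreases the absolute value of $m$, or fixes $m$ and increases that of $t$. So no orbit is periodic, and we have a system. Let $G$ be its group.

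Let $c=(a,m)\in A_q$, where $a,m$ are strings and $\mu(a)\le\operatorname{len}(m)$. The orbit of $c$ reaches a configuration in which $\operatorname{len}(m)=\mu(a)$ and all registers other than $a,m$ are zero. After that, $m$ never changes. Over $P_0$, the register $a$ is constant along orbits and the absolute value of $m$ never increases. So every configuration joined to $c$ over $P_0$ has the same $a$, and has $m$ at least as large in absolute value as this final one. Therefore
$$\mu(a)\lesssim\kappa(c)+1\lesssim\operatorname{len}(a)+\mu(a)+1.\tag{10}$$

### Proof of (a)

Suppose $c\in A_q$ is connected to a configuration $c'$ of weight at most $n$. If $c'$ lies over $P_0$, then both forward orbits stay over $P_0$, and $\kappa(c)\le n$.

Otherwise the orbit of $c'$ passes through some $c''=(a,t)\in A_q$, and $\kappa(c)=\kappa(c'')$. If no push onto $t$ occurs on the way, then $|c''|\lesssim n+1$. If one does, the last call of Try was entered at its beginning. Then $a,t$ are strings, $\mu(a)\le\operatorname{len}(t)$, and $\operatorname{len}(a)\lesssim n+1$, so (10) applies. Thus $F\preceq f_W$, and Proposition 13 gives $\mathrm{CL}_G\preceq f_W$.

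For a string $a$, let $c_i(a)\in A_{u_i}$ be the configuration with input $a$ and all other registers zero. If $\mu(a)<\infty$, the orbits of $c_1(a)$ and $c_2(a)$ reach the same $c\in A_q$. Lemma 14(a) and (10) give
$$\mu(a)\lesssim\mathrm{CL}_G(C\operatorname{len}(a)+C)+\operatorname{len}(a)+1 .$$
Hence $\mathrm{CL}_G\sim f_W$.

### Proof of (b)

Let $f$ be computable and take $\mu(a)=f(\operatorname{len}a)$. Then $M$ always accepts, and we may choose $M'$ so that it always halts. Every forward orbit is now finite, so connectivity in $\Gamma$ is decidable.

We solve the word problem in $S_k$ by induction on $k$. By the normal form theorem, it is enough to decide membership in each $H_u^k$. For $k=1$ this subgroup is trivial. For $2\le k\le17$, (3) reduces membership to a finite search.

For $k=18$, Lemma 5 reduces membership to listing the loops $w$ with $\|w\|\le N$. Such a loop has at most $N$ rough stops, each drawn from a computable finite set. The runs between stops are determined by their endpoints, and we can decide whether they exist. So the list is finite and computable.

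Membership in $A$ and in $2A$ is decided using $\mathrm{ab}$ and the word problem of $S$. Britton's lemma then solves the word problem of $G$. Since $\mathrm{CL}_G$ has a computable upper bound, the conjugacy problem of $G$ is solvable.

### Proof of (c)

Take $W=X\times\{0\}$, where $X\subseteq\{1,2\}^*$ is recursively enumerable but not recursive. The resulting group $G_X$ has $\mathrm{CL}_{G_X}\sim n$.

By Lemma 14, $g(c_1(a),c_2(a))$ is conjugate to $y_1y_2$ exactly when $a\in X$. So the conjugacy problem of $G_X$ is unsolvable. Because its conjugator length is linear, its word problem is unsolvable too.

Finally, $\mathrm{CL}_{G\times G_X}\sim\mathrm{CL}_G$ for every finitely presented $G$. ∎

## References

[BR] M. R. Bridson, T. R. Riley, *Snowflake groups and conjugacy length functions with non-integer exponents*, arXiv:2512.14038; *Groups with fast-growing conjugator length functions*, arXiv:2512.23674.

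[BRS] M. R. Bridson, T. R. Riley, A. W. Sale, *Conjugator length in finitely presented groups*, arXiv:2607.20401.

[DV] J. Deré, K. Vandermeersch, *Conjugator length in nilpotent groups*, arXiv:2609.14190.

[GMO] G. Goffer, M. Mihaila, D. Osin, *Conjugator length in finitely generated groups*, arXiv:2609.11880.

[GW1] C. Gillis, F. Wagner, *Conjugator length in finitely presented groups*, arXiv:2601.08053.

[GW2] C. Gillis, F. Wagner, *Conjugator lengths and isoperimetric functions*, arXiv:2608.30879.

[LS] R. C. Lyndon, P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977.

[S] J.-P. Serre, *Trees*, Springer, 1980.

[SBR] M. V. Sapir, J.-C. Birget, E. Rips, *Isoperimetric and isodiametric functions of groups*, Ann. of Math. 156 (2002), 345–466.

[V] L. Vandeputte, *The spectrum of conjugator length functions*, arXiv:2609.09968.
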